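\documentclass[11pt,reqno]{amsart}
\usepackage[margin=20mm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\allowdisplaybreaks
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Ee}{\mathbb E}
\newcommand{\I}{\mathbf 1}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\sL}{\mathcal L}
\newcommand{\E}{\mathscr E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\en}{\mathfrak e}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Homogenization for heavy-tailed and sparse long range conductances]{An exact effective medium formula and quantitative homogenization for heavy-tailed and sparse long range conductances}
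\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study random walks among independent long range conductances $C_{x,y}$ on $\Z^d$ in the transient stable regime. The conductances may vanish, be sparse, or have infinite mean. We prove that the walk homogenizes, with an algebraic rate and uniformly in time, to the walk with jump rates proportional to $\Ee[(C_{0,z}^{-1}+R+R')^{-1}]$, where $R$ and $R'$ are independent copies of the effective resistance to infinity. If $C_{x,y}=w_{x,y}|x-y|^{-d-\alpha}$ and the weights have tail index $\beta<1$, the quenched limit is stable of index $\beta(d+\alpha)-d$ rather than $\alpha$. For supercritical long range percolation we obtain a closed formula for the stable limit and algebraic rates of convergence to it.
\end{abstract}

\maketitle

\section{Introduction and main results}

Stochastic homogenization of non-local operators is well developed for coefficients with enough moments. The basic example is the generator
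\begin{equation}\label{e:L}
\sL^\w f(x)=\sum_{y\in\Z^d:\,y\ne x}(f(y)-f(x))\,C_{x,y}(\w)
\end{equation}
with the stable-like conductances
\begin{equation}\label{e:iid}
C_{x,y}=w_{x,y}|x-y|^{-d-\alpha},\qquad w_{x,y}=w_{y,x}\ge0\ \text{ i.i.d.\ copies of a random variable } w .
\end{equation}
Qualitative homogenization for this and related models is proved in \cite{CKK,CCKW21,FH}. A quenched invariance principle, under positive and negative moment conditions on $w$, is proved in \cite{CKW}. The first rates of convergence are due to Chen, Chen, Kumagai and Wang \cite{CCKW}. They assume that $w$ is bounded and $\alpha<2\wedge d$, and they point out that suitable moment conditions would suffice. The critical index $\alpha=2$ is studied in \cite{BRD,CGW}. In the results for $\alpha<2$, the limit is obtained by replacing the weights with their mean.

A second basic example behaves differently. In long range percolation, $C_{x,y}\in\{0,1\}$, and $C_{x,y}=1$ with probability of order $|x-y|^{-d-\alpha}$. The mean conductances are as before. However, a walk that crosses a long edge has a good chance of crossing it back, so the mean is no longer the right coefficient. Convergence to an $\alpha$-stable process was proved by coupling methods, by Crawford and Sly \cite{CS2} for $\alpha<1$ and by Berger and Tokushige \cite{BT} for $\alpha\in[1,2)$ and $d\ge2$. These theorems give no rate, and the model lies outside the scope of the analytic methods above (see the introduction of \cite{CKW}). For \eqref{e:iid} with weights of infinite mean, we know of no limit theorem in the literature.

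\medskip

This paper proves one quantitative theorem for all these models, with a closed formula for the homogenized kernel. We solve the resolvent equation with a plane wave as source and reduce the problem to computing the mean current through each edge. Two ingredients make this possible. The first is a bound for the current inside a cluster of large conductances (Lemma \ref{l:current}), which takes the place of moment conditions. The second is a rank-one formula combined with a quantitative form of transience (Propositions \ref{p:local} and \ref{p:long}), which evaluates the mean current through a long edge. No heat kernel or regularity estimates are needed as input.

Let $\w=(C_{x,y})$ be independent $[0,\infty)$-valued random variables indexed by the unordered pairs of distinct points of $\Z^d$, with a translation invariant joint law $\Pp$. Put
$$
j(z):=\Ee[C_{0,z}\wedge1],\qquad J(r):=\sum_{|z|\ge r}j(z).
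$$
Let $\cC$ be the set of points that lie in infinite clusters of the graph with edges $\{C_{x,y}>0\}$.

\medskip
\noindent{\bf Assumption (H)}: {\it There are positive constants $c_1,c_2,c_3,r_0,K_0,\sigma_0$ and $\sigma\in(0,2\wedge d)$ such that the following hold.
\begin{itemize}
\item[(H1)] $J(r)\le c_1r^{-\sigma_0}$ for all $r\ge1$.
\item[(H2)] $|y|^{d+\sigma}j(y)\le c_2|z|^{d+\sigma}j(z)$ whenever $|z|\ge|y|\vee r_0$.
\item[(H3)] Either {\rm(a)} $\Pp(C_{0,z}\ge c_3|z|^{-K_0})\ge c_3$ for all $z\ne0$, or {\rm(b)} almost surely no conductance lies in $(0,c_3)$ and $\cC\neq\emptyset$.
\end{itemize}}
\medskip

Conditions (H1) and (H2) involve only the truncated conductances $C_{0,z}\wedge 1$. In case (a) we have $\cC=\Z^d$ almost surely. Let $\theta:=\Pp(0\in\cC)>0$ and $\Pp^*:=\Pp(\,\cdot\,|\,0\in\cC)$.

Let $(X_t)$ be the Markov chain generated by \eqref{e:L}, with law $\mathbf P_x^\w$, heat kernel $p_t(x,y)$ and semigroup $P_t$. It does not explode (Lemma \ref{l:strong}). The effective resistance from $x$ to infinity is
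$$
R_x:=\int_0^\infty p_t(x,x)\,dt\in(0,\infty].
$$
Let $R$ and $R'$ have the law of $R_0$ under $\Pp$, and be independent of each other and of $\w$. Define
\begin{equation}\label{e:nu}
\nu(z):=\Ee\bigg[\frac1{C_{0,z}^{-1}+R+R'}\bigg],\qquad
\psi(\xi):=\frac1\theta\sum_{z\ne0}\nu(z)(1-\cos\xi\cdot z).
\end{equation}
Let $(\bar X_t)$ be the homogeneous walk on $\Z^d$, started at $0$, with jump rates $\nu(z)/\theta$. Its semigroup $\bar P_t$ is the Fourier multiplier $e^{-t\psi}$. Our main result is the following.

\begin{theorem}\label{T:main}
Under {\bf Assumption (H)}, there are $c_0<\infty$ and $\delta=\delta(d,\sigma_0,\sigma,K_0)>0$ such that
\begin{equation}\label{e:main}
\Ee^*\Big[\sup_{t\ge0}\big|\mathbf E_0^\w e^{i\xi\cdot X_t}-e^{-t\psi(\xi)}\big|^2\Big]\le c_0|\xi|^\delta\quad\text{for all }\xi\in\R^d,
\end{equation}
and, for all $g\in\ell^2(\Z^d)$ and $t\ge0$,
\begin{equation}\label{e:L2}
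\Ee\sum_{x\in\cC}|P_tg(x)-\bar P_tg(x)|^2\le c_0\int_{[-\pi,\pi]^d}|\xi|^\delta|\hat g(\xi)|^2\,d\xi .
\end{equation}
If the conductances take values in $\{0,1\}$, then \eqref{e:main} also holds for the discrete time simple random walk, with $t\in\mathbb N$ and with $\psi/\Ee^*[\deg(0)]$ in place of $\psi$.
\end{theorem}

The theorem does not assume that a scaling limit exists. It reduces that question to the classical theory of sums of i.i.d.\ random variables.

\begin{corollary}\label{C:equiv}
Under {\bf Assumption (H)}, the following holds for $\Pp^*$-a.e.\ $\w$. For any sequences $k_n\to\infty$ and $a_n>0$, the finite-dimensional distributions of $(k_n^{-1}X_{a_nt})_{t\ge0}$ under $\mathbf P_0^\w$ converge if and only if those of $(k_n^{-1}\bar X_{a_nt})_{t\ge0}$ converge, and then the limits agree.
\end{corollary}

For the model \eqref{e:iid}, put $\ell(t):=\Ee[w\wedge t]$. If $\Pp(w>t)$ is regularly varying with index $-\beta\in(-1,0)$, then $\ell$ is regularly varying with index $1-\beta$.

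\begin{theorem}\label{T:heavy}
Consider \eqref{e:iid} with any $\alpha>0$. Suppose that $\ell$ is regularly varying at infinity with index $1-\beta$, where $\beta\in(0,1]$, and that
$$
\gamma:=\beta(d+\alpha)-d\in(0,2\wedge d).
$$
Let $a_k:=k^\alpha/\ell(k^{d+\alpha})$. Then for a.e.\ $\w$ the finite-dimensional distributions of $(k^{-1}X_{a_kt})_{t\ge0}$ under $\mathbf P_0^\w$ converge to those of the symmetric $\gamma$-stable process with L\'evy measure $b_\beta|z|^{-d-\gamma}dz$, where
$$
b_\beta:=\Gamma(2-\beta)\,\Gamma(1+\beta)\,\Ee\big[(R+R')^{\beta-1}\big]\in(0,\infty).
$$
\end{theorem}

\begin{theorem}\label{T:rate}
Let $A,\e>0$ and $\gamma\in(0,2\wedge d)$, and consider one of the following models.
\begin{itemize}
\item[(I)] The model of Theorem $\ref{T:heavy}$, with $\ell(t)=At^{1-\beta}(1+O(t^{-\e}))$. Put $b:=Ab_\beta$.
\item[(II)] Long range percolation with $\Pp(C_{0,z}=1)=A|z|^{-d-\gamma}(1+O(|z|^{-\e}))$ and $\theta>0$. Put $b:=A\theta^{-1}\Ee[(1+R+R')^{-1}]$.
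\end{itemize}
Let $Z$ be the symmetric stable process with L\'evy measure $b|z|^{-d-\gamma}dz$, and let $\bar\sL$ be its generator. Then there is $\delta>0$ with the following properties.
\begin{itemize}
\item[(i)] Let $\lambda>0$, let $f$ be a Schwartz function, and put $u_k:=(\lambda-k^\gamma\sL^\w)^{-1}[f(\cdot/k)]$ and $\bar u:=(\lambda-\bar\sL)^{-1}f$. Then almost surely, for all large $k$,
$$
k^{-d}\sum_{x\in\cC}|u_k(x)-\bar u(x/k)|^2\le k^{-\delta}.
$$
\item[(ii)] For $\Pp^*$-a.e.\ $\w$ and all large $t$,
$$
\sup_{\|g\|_\infty+{\rm Lip}(g)\le1}\big|\mathbf E_0^\w g(t^{-1/\gamma}X_t)-\mathbf Eg(Z_1)\big|\le t^{-\delta}.
$$
In model {\rm(II)} this also holds for the discrete time simple random walk, with $b/\Ee^*[\deg(0)]$ in place of $b$.
\end{itemize}
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(1)] Formula \eqref{e:nu} describes three resistors in series. To use a long edge, a current must converge from the bulk to one endpoint, cross the edge, and spread out from the other endpoint. When $\beta=1$ the two outer resistors are negligible and $b_\beta=1$, which recovers the mean if it is finite. When $\beta<1$, and for percolation, they contribute to the limit.

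\item[(2)] Consider \eqref{e:iid} with $\alpha<2\wedge d$, as in \cite{CCKW}. Then $j(z)=\ell(|z|^{d+\alpha})|z|^{-d-\alpha}$, so (H2) holds with $\sigma=\alpha$, and (H3)(a) holds unless $w=0$ almost surely. Condition (H1) holds if $\Ee w^q<\infty$ for some $q>d/(d+\alpha)$. If $\Ee w^{d/(d+\alpha)}=\infty$, the total jump rates are infinite and there is no walk. Thus Theorem \ref{T:main} covers every law of $w$, except at the borderline where the model ceases to exist. Model (I) includes every nonzero $w$ with a moment of order greater than one, and the Pareto laws of index $\beta\in(d/(d+\alpha),1)$.

\item[(3)] For long range percolation, the existence of a stable limit is the result of \cite{CS2,BT}. The picture of a long edge with two independent transient ends is due to \cite{CS2}, where it is described through escape probabilities. What is new here for that model is the algebraic rate and the closed formula for $b$. Our proof is independent of those papers and of the heat kernel bounds of \cite{CS1}.

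\item[(4)] The rank-one formula \eqref{e:cavity} is the starting point of the effective medium approximation in physics; see \cite{Ki}, and \cite{TS} for long range jumps. That approximation replaces the rest of the network by a homogeneous one. Here the true resistances are kept, and the result is asymptotically exact. Plane waves on the probability space were used for local equations in \cite{CN}. Transience of long range percolation is due to Berger \cite{Be}, and Lemma \ref{l:dense} adapts the hierarchical construction of Biskup \cite{Bi}.

\item[(5)] We do not optimize $\delta$, and for bounded weights the explicit exponents of \cite{CCKW} are better than those our proof gives. We do not claim convergence in the Skorohod topology, which fails for long range percolation \cite{CS2}. The restriction $\sigma<d$ matters only for $d=1$. It cannot be dropped, because long range percolation on $\Z$ with $\gamma>1$ and all nearest neighbor edges present is diffusive \cite{CS2}.
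\end{itemize}
\end{remark}

Section \ref{s:prel} proves the geometric estimates and the locality of the resistance. Section \ref{s:energy} contains the energy estimates for plane waves and shows that short edges are negligible. Section \ref{s:long} computes the mean current through a long edge. The main results are proved in Section \ref{s:proof}, and the discrete time walk is treated in the appendix.

\medskip
\noindent{\bf Notation.} We write $B_r(x):=(x+[-r,r]^d)\cap\Z^d$ and $B_r:=B_r(0)$, and $\tau_x$ for the shifts of the environment. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on the law of $\w$ and on fixed parameters. A quantity is \emph{negligible} in $r$ if it is $O(r^{-\delta})$ for some $\delta>0$. An event is \emph{overwhelming} in $r$ if its complement has probability $O(r^{-p})$ for every $p$. For $A\subset\Z^d$ put
$$
\E_A(f):=\sum_{\{x,y\}\subset A}C_{x,y}|f(x)-f(y)|^2,\qquad \E:=\E_{\Z^d},
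$$
and let $f_A$ be the mean of $f$ over $A$ when $A$ is finite. Let $G_\lambda:=\int_0^\infty e^{-\lambda t}p_t\,dt$. We use the standard facts that, for every finite $A\ni x$,
\begin{equation}\label{e:green}
0\le G_\lambda(x,\cdot)\le G_\lambda(x,x),\qquad \E(G_\lambda(x,\cdot))\le G_\lambda(x,x),\qquad G_\lambda(x,x)\ge\frac1{\E(\I_A)+\lambda|A|}.
\end{equation}

\section{Preliminaries}\label{s:prel}

{\bf Assumption (H)} is in force in Sections \ref{s:prel}--\ref{s:long}. By (H3), $j$ does not vanish identically. Hence by (H2), after enlarging $r_0$,
\begin{equation}\label{e:jlow}
j(z)\gtrsim|z|^{-d-\sigma}\quad\text{for }|z|\ge r_0 .
\end{equation}

\begin{lemma}\label{l:j}
For $k\ge r_0$, $1\le L\le k$ and $z\neq0$,
\begin{gather}
k^{-\sigma}\lesssim J(k)\lesssim k^{-\sigma_0},\qquad j(z)\lesssim J(k)\,k^\sigma(|z|\wedge k)^{-d-\sigma},\label{e:j1}\\
J(L)\lesssim J(k)(k/L)^\sigma,\qquad k^{-2}\sum_{|z|\le L}|z|^2j(z)\lesssim J(k)(L/k)^{2-\sigma}.\label{e:j2}
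\end{gather}
Moreover, $\sum_zj(z)(1-\cos\xi\cdot z)\asymp J(1/|\xi|)$ for small $\xi\neq0$.
\end{lemma}

\begin{proof}
The bounds on $J(k)$ follow from \eqref{e:jlow} and (H1). Averaging (H2) over the shell $r\le|z|<2r$ gives $j(y)\lesssim J(r)r^\sigma|y|^{-d-\sigma}$ for $r\ge|y|\vee r_0$. The choice $r=k\vee|y|$ proves \eqref{e:j1}. Summation gives \eqref{e:j2} and the upper bound in the last claim.

For the lower bound, let $r\ge1/|\xi|$. The shell $2r\le|z|<4r$ contains a cube of side comparable to $r$, on which the mean of $1-\cos\xi\cdot z$ is bounded below. So by (H2),
$$
\sum_{r\le|y|<2r}j(y)\lesssim r^d\min_{2r\le|z|<4r}j(z)\lesssim\sum_{2r\le|z|<4r}j(z)(1-\cos\xi\cdot z).
$$
Now sum over $r=2^n/|\xi|$, $n\ge0$.
\end{proof}

Fix $M\ge1$ such that $\sum_z\Pp(C_{0,z}>M)\le1/2$. This is possible because $\Pp(C_{0,z}>M)\le j(z)$. Call a pair $e$ \emph{strong} if $C_e>M$, and \emph{weak} otherwise. Let $\cK(x)$ be the cluster of $x$ in the graph of strong edges, and put
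$$
W(x):=\sum_{y\in\cK(x)}\Big(1+\sum_{v}C_{y,v}\I_{\{C_{y,v}\le M\}}\Big).
$$
A superscript $e$ denotes a quantity computed after setting $C_e=0$. For $e=\{x,y\}$ put $W_e:=W^e(x)+W^e(y)$. Then $W_e$ is independent of $C_e$, and
\begin{equation}\label{e:We}
W_e\le W(x)+W(y),\qquad W(x)\le W_e+2M\lesssim W_e.
\end{equation}

\begin{lemma}\label{l:strong}
All moments of $W(0)$ are finite, and $R_x\ge1/W(x)$. The walk does not explode. For $s:=(\sigma_0\wedge1)/2$ and $T\ge1$,
\begin{equation}\label{e:disp}
\Ee\,\mathbf E_0^\w\Big[\sup_{t\le T}|X_t|^s\Big]\lesssim T.
\end{equation}
\end{lemma}

\begin{proof}
The size $|\cK(0)|$ is dominated by the total progeny of a Galton--Watson tree whose offspring number is a sum of independent Bernoulli variables with mean at most $1/2$. So it has all moments. Given the set of strong edges, the weak conductances are independent and bounded by $M$, and a weak $C_{y,y+z}$ has mean at most $2Mj(z)$. Hence the inner sums in $W(0)$ have uniformly bounded conditional moments, and Minkowski's inequality proves the first claim. The bound on $R_x$ is \eqref{e:green} with $A=\cK(x)$ and $\lambda=1$.

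The minimal heat kernel is symmetric and sub-Markovian. By stationarity, it follows that
\begin{equation}\label{e:stat}
\Ee\sum_xp_t(0,x)F(\tau_x\w)\le\Ee F\quad\text{for }F\ge0.
\end{equation}
So the mean number of jumps along weak edges before time $T$ is at most $TM\sum_zj(z)$. Between these jumps the walk stays in a finite set, so it does not explode.

Let $D(x):=\max_{y\in\cK(x)}|y-x|$. By subadditivity of $v\mapsto v^s$, the quantity $D(0)^s$ is at most the sum of $|z|^s$ over all $(x,z)$ such that $e=\{x,x+z\}$ is strong and $x\in\cK^e(0)$. Thus $\Ee D(0)^s\le\Ee|\cK(0)|\sum_z|z|^sj(z)<\infty$. Likewise, $\sup_{t\le T}|X_t|^s$ is at most $D(0)^s$ plus the sum of $|y-x|^s+D(y)^s$ over the weak jumps $x\to y$ before time $T$. If $e=\{x,y\}$ is weak, then $D(y)=D^e(y)$, and $D^e(y)$ is independent of $C_e$. By \eqref{e:stat}, the mean of this sum is at most $TM\sum_zj(z)(|z|^s+\Ee D(0)^s)$.
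\end{proof}

We need one result from percolation theory, \cite[Theorem 3.2]{Bi}. Suppose that independent translation invariant long range percolation has an infinite cluster, and that its edge probabilities satisfy $\liminf_{|z|\to\infty}|z|^{d+\sigma}p_z>0$ for some $\sigma\in(0,d)$. Then there are $\rho,\epsilon>0$ such that for all large $r$, with probability at least $1-e^{-\rho r^\epsilon}$, the graph restricted to a cube of side $r$ has a cluster of at least $\rho r^d$ points.

\begin{lemma}\label{l:dense}
For every $\eta>0$ there is $\rho>0$ such that, with overwhelming probability in $r$, a cube $Q$ of side $r$ contains a set $\cG(Q)$ with
$$
|\cG(Q)|\ge\rho r^d\quad\text{and}\quad|f(x)-f(y)|^2\le r^\eta\E_Q(f)\ \text{ for all }f\text{ and all }x,y\in\cG(Q).
$$
We choose $\cG(Q)$ as a function of the conductances inside $Q$.
\end{lemma}

\begin{proof}
The statement holds for some $\eta$. In case (a), with overwhelming probability any two points of $Q$ are joined through a third point of $Q$ by two edges of conductance at least $c_3(\sqrt d\,r)^{-K_0}$, and we take $\cG(Q)=Q$. In case (b), we take the cluster given by the theorem just quoted, which applies by \eqref{e:jlow}.

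Fix $\chi\in(\frac{d+\sigma}{2d},1)$. It suffices to show that the statement for $\eta$ implies it for any $\eta'>\chi\eta$. Cover at least half of $Q$ by disjoint subcubes of side $r'=\lfloor r^\chi\rfloor$, and condition on the conductances inside these. Let $A$ and $B$ be the sets attached to two different subcubes. The sum $\sum_{x\in A,y\in B}(C_{x,y}\wedge1)$ has independent terms in $[0,1]$. By \eqref{e:jlow} its mean is $\gtrsim r^{2d\chi-d-\sigma}$, a positive power of $r$. By the Chernoff bound, with overwhelming probability all these sums are at least $1$. Then for every $f$ there are $x'\in A$ and $y'\in B$ with $|f(x')-f(y')|^2\le\E_Q(f)$. Hence $|f(x)-f(y)|^2\le3(2(r')^\eta+1)\E_Q(f)$ for all $x\in A$ and $y\in B$. So the union of the sets attached to the subcubes has the required properties.
\end{proof}

\begin{proposition}\label{p:geom}
There are an integer $K\ge1$ and $\kappa>0$ such that for every integer $r\ge2$, outside an event of probability $O(r^{-\kappa})$, the following hold with $N=r^K$.
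\begin{itemize}
\item[(i)] $0\in\cC$ if and only if the cluster of $0$ in the graph restricted to $B_N$ has more than $r^d$ points. If $0\notin\cC$, the whole cluster of $0$ lies in $B_N$.
\item[(ii)] $|f(x)-f(y)|^2\le N^{2d}\E_{B_N}(f)$ for all $f$ and all $x,y\in\cC\cap B_r$.
\item[(iii)] If $0\in\cC$, then $|f(0)|^2\le N^{3d}\E_{B_N}(f)+r^{-\kappa}\E(f)$ for all $f\in\ell^2(\Z^d)$.
\end{itemize}
\end{proposition}

\begin{proof}
We may assume that $r$ is large. We use Lemma \ref{l:dense} with $\eta=(d-\sigma)/2$.

\smallskip
{\bf Step 1: a chain of cubes to infinity.} Let $Q_n:=([2^{n+1},3\cdot2^n)\times[0,2^n)^{d-1})\cap\Z^d$. These cubes are disjoint. For large $n$, condition on the conductances inside $Q_n$ and inside $Q_{n+1}$, and suppose that $A=\cG(Q_n)$ and $B=\cG(Q_{n+1})$ exist. For $x\in A$ and $y\in B$ put
$$
a_{xy}:=\frac{C_{x,y}\wedge1}{j(y-x)|A||B|},\qquad \bar a:=\Ee a_{xy}=\frac1{|A||B|},\qquad\Sigma:=\sum a_{xy}.
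$$
The $a_{xy}$ are independent. By \eqref{e:jlow}, with $0/0=0$,
\begin{equation}\label{e:avar}
\sum\Ee\, a_{xy}^2\le\sum\Ee\frac{a_{xy}^2}{C_{x,y}\wedge1}\lesssim2^{-n(d-\sigma)}=2^{-2n\eta}.
\end{equation}
For every $f$ we have the identity
$$
\Sigma\,(f_A-f_B)=\sum a_{xy}(f(x)-f(y))-\sum(a_{xy}-\bar a)(f(x)-f_A)+\sum(a_{xy}-\bar a)(f(y)-f_B).
$$
View the three terms as random linear functionals of $f$, measured against the Hilbert seminorms $\E^{1/2}$, $\E_{Q_n}^{1/2}$ and $\E_{Q_{n+1}}^{1/2}$ respectively. By the Cauchy--Schwarz inequality and \eqref{e:avar}, the squared norm of the first has mean $\lesssim2^{-2n\eta}$. The functionals $f\mapsto f(x)-f_A$ and $f\mapsto f(y)-f_B$ are fixed by the conditioning and have squared norm $\lesssim2^{n\eta}$. So by independence, the squared norms of the other two terms have mean $\lesssim2^{-n\eta}$. Also $\Ee\Sigma=1$ and ${\rm Var}\,\Sigma\lesssim2^{-2n\eta}$. Hence, outside an event of probability $O(2^{-n\eta/2})$,
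$$
|f_A-f_B|^2\lesssim2^{-n\eta/2}\E(f)\quad\text{for all }f.
$$
Let $n_0$ be the largest integer with $Q_{n_0}\subset B_r$, and sum over $n\ge n_0$. If $f\in\ell^2$, then $f_{\cG(Q_n)}\to0$. So outside an event of probability $O(r^{-\eta/2})$,
\begin{equation}\label{e:chain}
|f_{\cG(Q_{n_0})}|^2\lesssim r^{-\eta/2}\E(f)\quad\text{for all }f\in\ell^2(\Z^d).
\end{equation}
Applying this to indicators of finite clusters shows that $\cG(Q_{n_0})\subset\cC$. In particular $\cC\cap B_r\ne\emptyset$, and (iii) follows from (ii) and \eqref{e:chain}.

\smallskip
{\bf Step 2: proof of (i) and (ii).} In case (a) these follow, for $K\ge K_0$, from the two-step paths in the proof of Lemma \ref{l:dense}. Consider case (b). Tile $\Z^d$ by cubes of side $r$, and let $\mathbb G$ be the union of the sets $\cG(Q)$ over the tiles $Q\subset B_N$. With overwhelming probability all these sets exist, and the sets of any two adjacent tiles are joined by an edge, since the mean number of such edges is $\gtrsim r^{d-\sigma}$. Then $\mathbb G$ lies in one cluster of $B_N$, and $|\mathbb G|>r^d$ if $K\ge2$.

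Condition on the conductances inside the tiles, and explore the cluster of a point $x\in B_r$. At each step, examine one discovered point and reveal all its edges. Stop when a point of $\mathbb G$ is discovered, or an edge longer than $N/(4r^d)$ is found, or the cluster is exhausted, or $r^d$ steps have been made. Every examined point $v$ lies in $B_{N/2}\setminus\mathbb G$. If $Q'$ is a tile adjacent to that of $v$, then the pairs joining $v$ to $\cG(Q')$ have not been revealed before. By \eqref{e:jlow}, one of them is an edge with conditional probability $\gtrsim r^{-\sigma}$. Thus the probability of making $r^d$ steps without finding $\mathbb G$ is at most $\exp(-cr^{d-\sigma})$. Since $\Pp(C_{0,z}>0)\lesssim j(z)$, the probability of finding a long edge is $\lesssim r^dJ(N/(4r^d))$.

Choose $K$ large, and use (H1) and a union bound over $x$. Outside an event of probability $O(1/r)$, every $x\in B_r$ is either joined to $\mathbb G$ inside $B_N$, or has a cluster of at most $r^d$ points contained in $B_N$. As $\cC\cap B_r\ne\emptyset$, we get $\mathbb G\subset\cC$, and (i) follows. Any two points of $\cC\cap B_r$ are joined in $B_N$ by a path of at most $|B_N|$ edges, each of conductance at least $c_3$. This gives (ii).
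\end{proof}

\begin{proposition}\label{p:local}{\bf (Locality of the resistance)}
There is $\kappa\in(0,1)$ such that $\Pp^*(R_0>t)\lesssim t^{-\kappa}$ and the following holds. For each large $N$ there are a time $T>0$, an event $\Omega_N$ with $\Pp(\Omega_N^c)\lesssim N^{-\kappa}$, and a function $S\in(0,\infty]$ of the conductances inside $B_N$, such that on $\Omega_N${\rm:}
\begin{itemize}
\item[(i)] if $0\notin\cC$, then $S=R_0=\infty$ and the cluster of $0$ lies in $B_N$;
\item[(ii)] if $0\in\cC$, then with $q_N:=\mathbf P_0^\w(X\text{ leaves }B_N\text{ by time }T)$,
\begin{equation}\label{e:local}
\int_T^\infty p_t(0,0)\,dt+Tq_N+\frac{T^2}N+|S-R_0|\le N^{-\kappa}R_0<\infty .
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
Let $\kappa_1$ be the exponent of Proposition \ref{p:geom}, and let $f=G_\lambda(0,\cdot)$. When part (iii) of that proposition holds and $0\in\cC$, \eqref{e:green} gives $f(0)\le2r^{3dK}$. Letting $\lambda\to0$ proves the tail bound for $R_0$.

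Next we bound $\int_T^\infty p_t(0,0)\,dt$ on $\{0\in\cC\}$. Let $\mathcal B$ be the set of $x$ for which Proposition \ref{p:geom}(iii) fails in the environment $\tau_x\w$. By \eqref{e:stat}, $p_T(0,\mathcal B)$ has mean $O(r^{-\kappa_1})$. Since $p_t(0,0)$ is decreasing,
$$
\max_xp_T(0,x)\le p_{2T}(0,0)^{1/2}\le(R_0/T)^{1/2}.
$$
Each edge lies in at most $|B_{r^K}|$ translates of $B_{r^K}$. So Jensen's inequality and \eqref{e:green} give
$$
\int_0^\infty e^{-\lambda t}p_{T+t}(0,0)\,dt=\sum_xp_T(0,x)f(x)\lesssim R_0\,p_T(0,\mathcal B)+\Big(r^{4dK}(R_0/T)^{1/2}+r^{-\kappa_1}\Big)^{1/2}R_0^{1/2}.
$$
Let $\lambda\to0$, and take $r$ to be a sufficiently small power of $T$. Outside an event of negligible probability, $R_0\le r^{\kappa_1/4}$ and $p_T(0,\mathcal B)\le r^{-\kappa_1/2}$. Then $\int_T^\infty p_t(0,0)\,dt\lesssim r^{-\kappa_1/4}$, which is negligible in $T$.

Now let $T=N^{s/4}$, with $s$ as in \eqref{e:disp}. Then $\Ee[Tq_N]\lesssim N^{-s/2}$ and $T^2/N\le N^{-1/2}$. Let $p^N_t$ be the heat kernel of the walk that uses only the edges inside $B_N$. Put $S:=\int_0^Tp^N_t(0,0)\,dt$ if the local criterion of Proposition \ref{p:geom}(i), with $r=\lfloor N^{1/K}\rfloor$, is met. Put $S:=\infty$ otherwise. The two walks can be coupled until $X$ leaves $B_N$. So when $S$ is finite,
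$$
|S-R_0|\le Tq_N+\int_T^\infty p_t(0,0)\,dt.
$$
Thus, outside an event of negligible probability, (i) holds and, if $0\in\cC$, the left side of \eqref{e:local} is at most $N^{-2\kappa}$ for some $\kappa>0$. Finally, $R_0\ge1/W(0)\ge N^{-\kappa}$ outside an event of probability $O(N^{-\kappa})$.
\end{proof}

For $r\in(0,\infty]$ put
$$
h_z(r):=\Ee\Big[\frac{C_{0,z}}{1+rC_{0,z}}\Big],\qquad h_z(\infty):=0,
$$
so that $\nu(z)=\Ee h_z(R+R')$. The function $h_z(r)$ decreases in $r$, while $rh_z(r)$ increases. Hence, for finite $r,r'$ and $j(z)>0$,
\begin{equation}\label{e:h}
\frac{j(z)}{1+r}\le h_z(r)\le j(z)\Big(1+\frac1r\Big),\qquad\Big|\log\frac{h_z(r)}{h_z(r')}\Big|\le\Big|\log\frac r{r'}\Big|.
\end{equation}
Since $\Pp(R<\infty)=\theta$ and $\Ee[1/R]<\infty$, we conclude from Lemma \ref{l:j} that
\begin{equation}\label{e:psi}
\nu(z)\asymp j(z),\qquad\psi(\xi)\asymp J(1/|\xi|)\ \text{ for small }\xi\ne0.
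\end{equation}

\section{Energy estimates for plane waves}\label{s:energy}

In this section and the next, we fix $\xi$ with $k:=1/|\xi|$ large, and $\lambda\in\{\psi(\xi),2\psi(\xi)\}$. Thus $\lambda\asymp J(k)$ and $\lambda\le1$. ``Negligible'' now refers to $k$, and all bounds are uniform in $\xi$ and $z$. Define
$$
u(x):=\lambda\sum_yG_\lambda(x,y)e^{i\xi\cdot y},\qquad U:=u(0),\qquad m:=\Ee^*U.
$$
Then $|u|\le1$ and $u(x)=e^{i\xi\cdot x}U(\tau_x\w)$. Because the walk does not explode, $u$ is the unique bounded solution of $(\lambda-\sL^\w)u=\lambda e^{i\xi\cdot x}$. Our goal is to show that $m$ is close to $\lambda/(\lambda+\psi(\xi))$.

Write $\nabla_zu:=u(z)-u(0)$, and let $I_z:=C_{0,z}\nabla_zu$ be the current through $\{0,z\}$. For a bounded random variable $F$, define the energy density
$$
\en_F:=\sum_zC_{0,z}|e^{i\xi\cdot z}F\circ\tau_z-F|^2 .
$$
Let $\bar\en$ be the mean of $\en_U\circ\tau_y$ over $y\in\cK(0)$. By the mass transport principle, $\Ee\bar\en=\Ee\en_U$.

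\begin{lemma}\label{l:current}
Let $e=\{0,z\}$. Then $|I_z|\lesssim(C_e\wedge1)W_e$. If $e$ is strong, then also $|I_z|\le W(0)(2\lambda+\bar\en^{1/2})$.
\end{lemma}

\begin{proof}
If $e$ is weak, then $|I_z|\le2M(C_e\wedge1)$. Suppose that $e$ is strong and $I_z\ne0$. Let $g$ be the real part of $u$ multiplied by a unit complex number, chosen so that $g(z)-g(0)=|\nabla_zu|$. Sum $\sL^\w g$ over the finite set $A:=\{y\in\cK(0):g(y)\le g(0)\}$. The edges inside $A$ cancel. Each strong edge leaving $A$ makes a positive contribution, and that of $e$ equals $|I_z|$. Since $|\sL^\w u|\le2\lambda$, we get
$$
|I_z|\le\sum_{y\in\cK(0)}\Big(2\lambda+\sum_vC_{y,v}\I_{\{C_{y,v}\le M\}}|u(v)-u(y)|\Big).
$$
The right side is at most $2W(0)\lesssim W_e$. By the Cauchy--Schwarz inequality and $|\cK(0)|\le W(0)$, it is also at most $W(0)(2\lambda+\bar\en^{1/2})$.
\end{proof}

\begin{proposition}\label{p:id}
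We have $\Ee\en_U\le\lambda/2$ and
\begin{equation}\label{e:id}
\lambda(1-\Ee U)=\frac12\sum_z(e^{-i\xi\cdot z}-1)\,\Ee I_z .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{l:current}, $\sum_z\Ee|I_z|\lesssim\sum_zj(z)<\infty$. The equation for $u$ at the origin reads $\sum_zI_z=\lambda(U-1)$. Also $I_{-z}\circ\tau_z=-e^{-i\xi\cdot z}I_z$, so $\Ee I_{-z}=-e^{-i\xi\cdot z}\Ee I_z$. Pairing $z$ with $-z$ gives \eqref{e:id}. Next,
$$
\en_U=\sum_zC_{0,z}\big(|u(z)|^2-|u(0)|^2\big)-2\,{\rm Re}\Big(\overline U\sum_zI_z\Big).
$$
The terms of the first sum are bounded by $2|I_z|$, and their means are odd in $z$ by stationarity. Hence $\Ee\en_U=2\lambda\,\Ee[{\rm Re}\,U-|U|^2]\le\lambda/2$.
\end{proof}

\begin{proposition}\label{p:short}
For $1\le L\le k$,
$$
\sum_{|z|\le L}\frac{|z|}k\,\Ee|I_z|\lesssim\lambda\,(L/k)^{1-\sigma/2}.
$$
\end{proposition}

\begin{proof}
Put $q:=k^{-2}\sum_{|z|\le L}|z|^2j(z)$. By \eqref{e:j2}, $q\lesssim\lambda(L/k)^{2-\sigma}$, so it suffices to prove the bound $(q\lambda)^{1/2}$. By the Cauchy--Schwarz inequality, the weak edges contribute at most $(Mq\,\Ee\en_U)^{1/2}$.

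For the strong edges, put $\Lambda:=k^{-1}\sum_{|z|\le L}|z|\I_{\{C_{0,z}>M\}}$. By Lemma \ref{l:current}, their contribution is at most
$$
\Ee\big[\Lambda W(0)(2\lambda+\bar\en^{1/2})\big]\lesssim\big(\lambda\,\Ee[\Lambda^2W(0)^2]\big)^{1/2}.
$$
The origin has at most $W(0)$ strong edges. So by \eqref{e:We} and independence,
$$
\Ee[\Lambda^2W(0)^2]\lesssim k^{-2}\sum_{|z|\le L}|z|^2\,\Ee\big[\I_{\{C_{0,z}>M\}}W_{\{0,z\}}^3\big]\lesssim q.\qedhere
$$
\end{proof}

\section{The mean current through a long edge}\label{s:long}

Let $K$ be as in Proposition \ref{p:geom}, and fix $N:=\lfloor k^{\sigma_0/(12dK)}\rfloor$. By \eqref{e:j1}, $\sigma_0\le\sigma<2$. Thus $N\le k^{1/6}$ and $N^{6dK}\lambda\lesssim k^{-\sigma_0/2}$. Let $\kappa$, $T$, $\Omega_N$ and $S$ be given by Proposition \ref{p:local}.

The next lemma says that a function of small energy is nearly uncorrelated with local functions.

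\begin{lemma}\label{l:avg}
Let $|F|\le2$ and $\Ee\en_F\lesssim\lambda$. Let $H$ vanish on $\{0\notin\cC\}$, with $\Ee|H|^2\lesssim1$. Suppose that $\Ee|H-H'|$ is negligible, where $|H'|\lesssim N^{1/4}$ and $H'$ depends only on the conductances inside $B_N$ and inside $B_N(z)$, for some $z$. Then $\Ee[HF]-\Ee[H]\,\Ee^*[F]$ is negligible.
\end{lemma}

\begin{proof}
Put $r:=N^2$ and $f(x):=e^{i\xi\cdot x}F(\tau_x\w)$. Let $F^\circ$ be the value of $f$ at the first point of $\cC\cap B_r$ in a fixed order, or $0$ if there is no such point. Put
$$
\Delta:=\max_{x\in\cC\cap B_r}|F(\tau_x\w)-F^\circ|\le4,
$$
with $\Delta=0$ if the set is empty. Since $\Ee\,\E_{B_{r^K}}(f)\lesssim r^{dK}\lambda$, Proposition \ref{p:geom}(ii) bounds $\Ee\Delta^2$ by a multiple of $r^{3dK}\lambda+(r/k)^2$ plus a negligible probability. So $\Ee\Delta^2$ is negligible.

Let $\langle H\rangle$ be the mean of $H\circ\tau_x$ over $x\in B_r$. By stationarity, $\Ee[HF]=\Ee\langle HF\rangle$. As $H\circ\tau_x=0$ for $x\notin\cC$,
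$$
\big|\Ee[HF]-\Ee[\langle H\rangle F^\circ]\big|\le(\Ee|H|^2)^{1/2}(\Ee\Delta^2)^{1/2}.
$$
For each $x$, the variable $H'\circ\tau_x$ is independent of $H'\circ\tau_y$ for all but $O(N^d)$ values of $y$. Hence ${\rm Var}\langle H'\rangle\lesssim N^{1/2}(N/r)^d\le N^{-1/2}$, and $\Ee|\langle H\rangle-\Ee H|$ is negligible. Therefore $\Ee[HF]-\Ee[H]\,\Ee[F^\circ]$ is negligible. The special case $H=\I_{\{0\in\cC\}}$, $H'=\I_{\{S<\infty\}}$ shows that $\Ee[F^\circ]-\Ee^*[F]$ is negligible.
\end{proof}

\begin{proposition}\label{p:long}
There is $\delta_1>0$ such that, for all $|z|\ge\sqrt k$,
$$
\big|\Ee I_z-m\,\nu(z)(e^{i\xi\cdot z}-1)\big|\lesssim j(z)\,k^{-\delta_1}.
$$
\end{proposition}

\begin{proof}
{\bf Step 1: removing the edge.} Let $e=\{0,z\}$ and $\varphi:=\I_{\{z\}}-\I_{\{0\}}$. Put
$$
\varrho:=\langle\varphi,G_\lambda\varphi\rangle=G_\lambda(0,0)+G_\lambda(z,z)-2G_\lambda(0,z),\qquad\varrho^e:=\langle\varphi,G^e_\lambda\varphi\rangle\le2/\lambda .
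$$
Restoring the edge $e$ adds $-C_e\langle\varphi,\cdot\rangle\varphi$ to the generator. Therefore the bounded function
$$
u^e-\frac{C_e\nabla_zu^e}{1+C_e\varrho^e}\,G^e_\lambda\varphi
$$
solves the equation for $u$, and so it equals $u$. The same argument applies to $G_\lambda\varphi$. This gives
\begin{equation}\label{e:cavity}
\nabla_zu=\frac{\nabla_zu^e}{1+C_e\varrho^e},\qquad\varrho=\frac{\varrho^e}{1+C_e\varrho^e}.
\end{equation}
The variables $u^e$ and $\varrho^e$ are independent of $C_e$. So the conditional expectation of $I_z$, given all the other conductances, is
$$
\bar I_z:=h_z(\varrho^e)\,\nabla_zu^e .
$$
By Lemma \ref{l:current}, $|\bar I_z|\lesssim j(z)W_e$.

\smallskip
{\bf Step 2: separating the two ends.} Put $H:=h_z(R_0+R_z)/j(z)$. It vanishes unless $0,z\in\cC$, and $0\le H\le1+W(0)$ by \eqref{e:h}. We claim that
\begin{equation}\label{e:step2}
\Ee\big|\bar I_z/j(z)-H\nabla_zu\big|\quad\text{is negligible.}
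\end{equation}
Both terms have bounded second moments, so we may discard an event of negligible probability. By \eqref{e:j1}, $j(z)\lesssim\lambda k^{-(d-\sigma)/2}$. By Markov's inequality, we may therefore assume that $C_e\le\lambda k^{-(d-\sigma)/4}$. We also assume that $\w$ and $\tau_z\w$ lie in $\Omega_N$. By \eqref{e:cavity}, $\nabla_zu^e$ and $\varrho^e$ then agree with $\nabla_zu$ and $\varrho$ up to a factor $1+O(k^{-(d-\sigma)/4})$.

Suppose first that $0,z\in\cC$. Since $\lambda\le1/N$, \eqref{e:local} gives
$$
0\le R_0-G_\lambda(0,0)\le\lambda T^2+\int_T^\infty p_t(0,0)\,dt\le N^{-\kappa}R_0,
$$
and the same holds at $z$. Since $z\notin B_N$ and $p_t(0,z)^2\le p_t(0,0)p_t(z,z)$, it also gives
$$
G_\lambda(0,z)\le Tq_N+N^{-\kappa}(R_0R_z)^{1/2}\le2N^{-\kappa}(R_0+R_z).
$$
Thus $\varrho=(R_0+R_z)(1+O(N^{-\kappa}))$. By \eqref{e:h}, the difference in \eqref{e:step2} is at most a negligible multiple of $H$.

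Suppose next that $0\notin\cC$; the case $z\notin\cC$ is symmetric. Then $H=0$, we are in case (b), and the cluster of $0$ lies in $B_N$. Hence $G_\lambda(0,z)=0$, and \eqref{e:green} gives $\varrho^e\ge\varrho\ge1/(\lambda|B_N|)$. Consequently
$$
h_z(\varrho^e)\le\Pp(C_e>0)/\varrho^e\lesssim j(z)\lambda N^d,
$$
and $\lambda N^d$ is negligible. This proves \eqref{e:step2}.

\smallskip
{\bf Step 3: averaging.} Put $A:=N^{\kappa/4}$ and $H':=A\wedge\big(h_z(S+S\circ\tau_z)/j(z)\big)$. If $\w$ and $\tau_z\w$ lie in $\Omega_N$, then $|H\wedge A-H'|\lesssim AN^{-\kappa}$ by \eqref{e:h} and Proposition \ref{p:local}. This difference is always at most $A$, and $\Ee[H-H\wedge A]\le\Ee[H^2]/A$. So $\Ee|H-H'|$ is negligible.

The boxes $B_N$ and $B_N(z)$ are disjoint, so $S$ and $S\circ\tau_z$ are independent. The same comparison, made in two independent environments, shows that $\Ee H'-\nu(z)/j(z)$ is negligible. Hence so is $\Ee H-\nu(z)/j(z)$. Finally,
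$$
\Ee[H\nabla_zu]=e^{i\xi\cdot z}\,\Ee[(H\circ\tau_{-z})U]-\Ee[HU].
$$
Lemma \ref{l:avg} applies to both terms, with $F=U$. It shows that the right side equals $m(e^{i\xi\cdot z}-1)\Ee H$ up to a negligible error. Together with \eqref{e:step2} and $\Ee I_z=\Ee\bar I_z$, this proves the proposition.
\end{proof}

\section{Proofs of the main results}\label{s:proof}

For $F\in L^2(\Pp^*)$ define
$$
\Pi^\xi_tF(\w):=\sum_xp_t(0,x)e^{i\xi\cdot x}F(\tau_x\w).
$$
By symmetry and stationarity, this is a strongly continuous semigroup of self-adjoint contractions. Moreover $\Pi^0_t$ is Markovian, $|\Pi^\xi_tF|\le\Pi^0_t|F|$, and $\Pi^\xi_t1=\mathbf E_0^\w e^{i\xi\cdot X_t}$. Stein's maximal theorem for symmetric Markov semigroups \cite[Chapter III]{St} states that the operator $\Pi^*F:=\sup_{t\ge0}\Pi^0_t|F|$ is bounded on $L^2(\Pp^*)$.

\begin{proof}[Proof of Theorem $\ref{T:main}$]
We may assume that $k=1/|\xi|$ is large. Write $\psi=\psi(\xi)$, and write $U_\lambda$ and $m_\lambda$ for $U$ and $m$.

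\smallskip
{\bf Step 1: the mean.} By the definition of $\psi$,
$$
m_\lambda\theta\psi=\frac12\sum_z(e^{-i\xi\cdot z}-1)\,m_\lambda\nu(z)(e^{i\xi\cdot z}-1).
$$
Subtract this from \eqref{e:id}, and split the sum at $|z|=L\in[\sqrt k,k]$. Propositions \ref{p:short} and \ref{p:long}, with \eqref{e:j2} and \eqref{e:psi}, give
$$
\big|\lambda(1-\Ee U_\lambda)-m_\lambda\theta\psi\big|\lesssim\lambda(L/k)^{1-\sigma/2}+\lambda(k/L)^\sigma k^{-\delta_1}.
$$
Take $L=k^{1-\eta}$ with $\eta>0$ small. Then the right side is $\lambda$ times a negligible quantity. On $\Omega_N\cap\{0\notin\cC\}$ the walk stays in $B_N$, so $|1-U_\lambda|\lesssim N/k$ there. Hence $1-\Ee U_\lambda$ differs from $\theta(1-m_\lambda)$ by a negligible amount. It follows that
\begin{equation}\label{e:m}
m_\lambda-\frac\lambda{\lambda+\psi}\quad\text{is negligible for }\lambda\in\{\psi,2\psi\}.
\end{equation}

\smallskip
{\bf Step 2: from the mean to concentration.} Let $\sL_\xi$ be the generator of $\Pi^\xi_t$, and let $\mu$ be the spectral measure of $-\sL_\xi$ at the constant function $1$. Since $U_\lambda=\lambda(\lambda-\sL_\xi)^{-1}1$, we have $m_\lambda=\int\frac\lambda{\lambda+v}\,\mu(dv)$. Put $V:=2U_\psi$. By partial fractions,
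\begin{equation}\label{e:V}
\Ee^*|V-1|^2=\int\Big(\frac{\psi-v}{\psi+v}\Big)^2\mu(dv)\le2\int\frac{(\psi-v)^2\,\mu(dv)}{(\psi+v)(2\psi+v)}=2+8m_\psi-9m_{2\psi}.
\end{equation}
By \eqref{e:m}, the right side equals $2+4-6=0$ up to a negligible error.

\smallskip
{\bf Step 3: all times.} We have $\sL_\xi V=-\psi V+2\psi(V-1)$. Duhamel's formula gives
$$
\Pi^\xi_tV-e^{-t\psi}V=2\psi\int_0^te^{-(t-t')\psi}\,\Pi^\xi_{t'}(V-1)\,dt' .
$$
Therefore
$$
\mathscr D(\xi):=\sup_{t\ge0}|\Pi^\xi_t1-e^{-t\psi}|\le4\,\Pi^*(V-1).
$$
Now \eqref{e:main} follows from \eqref{e:V} and the maximal theorem.

For \eqref{e:L2}, let $\bar p_t$ be the law of $\bar X_t$. By stationarity, the left side of \eqref{e:L2} equals
$$
\theta\,\Ee^*\sum_x\Big|\sum_z(p_t(0,z)-\bar p_t(z))g(x+z)\Big|^2=\frac\theta{(2\pi)^d}\int_{[-\pi,\pi]^d}\Ee^*\big|\Pi^\xi_t1-e^{-t\psi(\xi)}\big|^2\,|\hat g(\xi)|^2\,d\xi ,
$$
where we used Plancherel's identity. So \eqref{e:L2} follows from \eqref{e:main}. The discrete time statement is proved in Appendix \ref{app}.
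\end{proof}

\begin{proof}[Proof of Corollary $\ref{C:equiv}$]
Consider the increments of $X$ over $p$ consecutive time intervals of lengths $s_1,\dots,s_p$. By the Markov property, their joint characteristic function is $\Pi^{\xi_1}_{s_1}\cdots\Pi^{\xi_p}_{s_p}1$. A telescoping sum gives
$$
\sup_{s_1,\dots,s_p}\Big|\Pi^{\xi_1}_{s_1}\cdots\Pi^{\xi_p}_{s_p}1-\prod_{l=1}^pe^{-s_l\psi(\xi_l)}\Big|\le\sum_{l=1}^p(\Pi^*)^{l-1}\mathscr D(\xi_l).
$$
Take $\xi_l=2^{-n}\zeta_l$. By \eqref{e:main} and the maximal theorem, the $L^2(\Pp^*)$-norm of the right side is summable in $n$. By Fubini's theorem, for $\Pp^*$-a.e.\ $\w$ the left side tends to $0$ for every $p$ and Lebesgue-a.e.\ $(\zeta_1,\dots,\zeta_p)$. Fix such an $\w$.

If characteristic functions converge almost everywhere to a characteristic function, then the laws converge weakly, as one sees by testing against Schwartz functions. This proves the corollary when each $k_n$ is a power of $2$. In general, every subsequence has a further subsequence along which $k_n/2^{\lfloor\log_2k_n\rfloor}$ converges in $[1,2]$, and the claim follows.
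\end{proof}

\begin{proof}[Proof of Theorem $\ref{T:heavy}$]
Here $j(z)=\ell(|z|^{d+\alpha})|z|^{-d-\alpha}$ is regularly varying in $|z|$ with index $-d-\gamma$. By Potter's bounds \cite[Theorem 1.5.6]{BGT}, (H1) and (H2) hold for any $0<\sigma_0<\gamma<\sigma<2\wedge d$. Also (H3)(a) holds, so $\theta=1$.

Put $t:=|z|^{d+\alpha}$ and $\widehat R:=R+R'$. The identity $\frac x{1+x}=\int_0^\infty(x\wedge v)\frac{2\,dv}{(1+v)^3}$ gives
\begin{equation}\label{e:nuell}
\nu(z)=\frac1t\,\Ee\int_0^\infty\ell\Big(\frac{vt}{\widehat R}\Big)\frac{2\,dv}{(1+v)^3}.
\end{equation}
Since $\ell$ is concave and increasing, $\ell(at)/\ell(t)\le1\vee a$. Also $\Ee[1/\widehat R]<\infty$. By dominated convergence, as $|z|\to\infty$,
$$
\frac{\nu(z)}{j(z)}\to\Ee\big[\widehat R^{\beta-1}\big]\int_0^\infty\frac{2v^{1-\beta}}{(1+v)^3}\,dv=b_\beta .
$$
This constant is positive and finite, because $\widehat R<\infty$ almost surely and $\Ee[1/\widehat R]<\infty$. By Potter's bounds and dominated convergence for Riemann sums,
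$$
a_k\psi(\xi/k)\to b_\beta\int_{\R^d}(1-\cos\xi\cdot z)|z|^{-d-\gamma}\,dz .
$$
So $k^{-1}\bar X_{a_kt}$ has the stated limit, and Corollary \ref{C:equiv} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{T:rate}$]
Both models satisfy {\bf Assumption (H)}. Below we decrease $\e$ and $\delta$ as needed.

\smallskip
{\bf Step 1: the symbol.} We claim that
\begin{equation}\label{e:nuasy}
\theta^{-1}\nu(z)=b|z|^{-d-\gamma}(1+O(|z|^{-\e})).
\end{equation}
In model (II) this is clear, because $\nu(z)=\Pp(C_{0,z}=1)\,\Ee[(1+R+R')^{-1}]$. In model (I), $|\ell(t)-At^{1-\beta}|\lesssim t^{1-\beta-\e}$ for all $t>0$. For small $\e$, $\Ee[\widehat R^{\beta-1+\e}]<\infty$ by Lemma \ref{l:strong} and Proposition \ref{p:local}. So \eqref{e:nuasy} follows from \eqref{e:nuell}.

Let $\bar\psi(\xi):=b\int(1-\cos\xi\cdot z)|z|^{-d-\gamma}dz$, a constant multiple of $|\xi|^\gamma$. Compare each term of $\psi$ with the integral over the unit cube centered at $z$. For $|\xi|\le1$ and $\e<1\wedge(2-\gamma)$,
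$$
|\psi(\xi)-\bar\psi(\xi)|\lesssim|\xi|^2+\sum_{z\ne0}\Big(\frac{1\wedge|\xi|^2|z|^2}{|z|^{d+\gamma+\e}}+\frac{|\xi|(1\wedge|\xi||z|)}{|z|^{d+\gamma}}\Big)\lesssim|\xi|^{\gamma+\e}.
$$
Hence $\sup_t|e^{-t\psi(\xi)}-e^{-t\bar\psi(\xi)}|\lesssim|\xi|^\e$. So \eqref{e:main} and \eqref{e:L2} remain true with $\bar\psi$ in place of $\psi$.

\smallskip
{\bf Step 2: proof of (i).} Put $\|g\|_k^2:=k^{-d}\sum_{x\in\cC}|g(x)|^2$. The Sobolev inequality on cubes of side $1/k$ gives $\|g(\cdot/k)\|_k\lesssim\|g\|_{H^d(\R^d)}$. Split $f=f'+f''$, where $\hat f'=\hat f\,\I_{\{|\zeta|\le\sqrt k\}}$. Then $\|f''\|_{H^d}\lesssim1/k$, so the contributions of $f''$ to $u_k$ and to $\bar u(\cdot/k)$ are $O(1/k)$ in this norm. The lattice Fourier transform of $f'(\cdot/k)$ is supported in $\{|\xi|\le k^{-1/2}\}$. On this function the multiplier $e^{-t\bar\psi}$ acts as the semigroup of $Z$. Integrating \eqref{e:L2} in time, we obtain
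$$
\Ee\|u_k-\bar u(\cdot/k)\|_k^2\lesssim k^{-\delta}.
$$
Let $k_n:=n^p$ with an integer $p>2/\delta$. By the Borel--Cantelli lemma, $\|u_{k_n}-\bar u(\cdot/k_n)\|_{k_n}^2\le k_n^{-\delta/2}$ for all large $n$.

It remains to interpolate between $k_n$ and $k_{n+1}$. Both $x\cdot\nabla f$ and $x\cdot\nabla\bar u$ belong to $H^d$. For the second, this holds because $\zeta\cdot\nabla(\lambda+\bar\psi(\zeta))^{-1}$ is bounded. So for $k_n\le k\le k_{n+1}$, the functions $f(\cdot/k)$ and $\bar u(\cdot/k)$ are within $O(1/n)$ of $f(\cdot/k_n)$ and $\bar u(\cdot/k_n)$ in the norm $\|\cdot\|_k$. By the spectral theorem, $(\lambda-k^\gamma\sL^\w)^{-1}$ and $(\lambda-k_n^\gamma\sL^\w)^{-1}$ differ by $O(1/n)$ in operator norm. Since $1/n\lesssim k^{-1/p}$, this proves (i).

\smallskip
{\bf Step 3: proof of (ii).} Let $k=2^n$ and $k^\gamma\le t<(2k)^\gamma$. Let $\mathsf m$ be the quenched law of $X_t/k$, and let $\bar{\mathsf m}$ be the law of $Z_{t/k^\gamma}$. Their characteristic functions at $\zeta$ differ by at most $\bar{\mathscr D}(\zeta/k)$, where $\bar{\mathscr D}$ is $\mathscr D$ with $\bar\psi$ in place of $\psi$.

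For $a\ge1$, let $\chi$ be a $1$-Lipschitz function with values in $[0,1]$, equal to $1$ on $\{|x|\le a\}$ and to $0$ on $\{|x|\ge2a\}$. Let $\|g\|_\infty+{\rm Lip}(g)\le1$. By convolution, $g\chi$ is uniformly within $O(1/a)$ of a function whose Fourier transform is $O(a^d)$ and is supported in $\{|\zeta|\le a\}$. Hence
$$
|(\mathsf m-\bar{\mathsf m})(g\chi)|\lesssim a^{-1}+a^d\int_{|\zeta|\le a}\bar{\mathscr D}(\zeta/k)\,d\zeta .
$$
We have $\bar{\mathsf m}(1-\chi)\lesssim a^{-\gamma}$, and the case $g=1$ then controls $\mathsf m(1-\chi)$. So $|(\mathsf m-\bar{\mathsf m})(g)|$ obeys the same bound with an extra term $a^{-\gamma}$.

This bound does not depend on $g$ or on $t\in[k^\gamma,(2k)^\gamma)$. Its mean is $\lesssim a^{-(1\wedge\gamma)}+a^{2d}(a/k)^{\delta/2}$, which is negligible when $a$ is a small power of $k$. The Borel--Cantelli lemma in $n$ now proves (ii). The argument uses only \eqref{e:main}, so it applies to the discrete time walk as well.
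\end{proof}

\appendix
\section{The discrete time walk}\label{app}

Suppose that the conductances take values in $\{0,1\}$. Let $\mathsf d:=\deg(0)$, which has all moments, and let $\bar{\mathsf d}:=\Ee^*\mathsf d\ge1$. On $\{0\in\cC\}$ define
$$
Q_\xi F:=\mathsf d^{-1}\sum_zC_{0,z}e^{i\xi\cdot z}F\circ\tau_z .
$$
Then $\sL_\xi=\mathsf d(Q_\xi-1)$ on bounded functions, and $Q_\xi^n1$ is the characteristic function of the simple random walk at time $n$. Keep the notation of Section \ref{s:long}, with $\lambda=\psi=\psi(\xi)$, and put
$$
\lambda':=\psi/\bar{\mathsf d},\qquad U':=\lambda'(1+\lambda'-Q_\xi)^{-1}1,\qquad F:=(U'-U)\I_{\{0\in\cC\}}.
$$
We have $|U'|\le1$, $(\lambda'\mathsf d-\sL_\xi)U'=\lambda'\mathsf d$ and $(\lambda'\bar{\mathsf d}-\sL_\xi)U=\lambda'\bar{\mathsf d}$. Hence
$$
(\lambda'\mathsf d-\sL_\xi)F=\lambda'H(1-U),\qquad\text{where }H:=(\mathsf d-\bar{\mathsf d})\I_{\{0\in\cC\}}.
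$$
Multiplying by $\overline F$ and taking expectations gives
\begin{equation}\label{e:disc}
\lambda'\,\Ee[\mathsf d|F|^2]+\tfrac12\Ee\en_F=\lambda'\,\Ee[H(1-U)\overline F].
\end{equation}
In particular, $\Ee\en_F\lesssim\lambda$.

Let $\mathsf d_N$ be the number of neighbors of $0$ in $B_N$, and put $H':=(\mathsf d_N\wedge N^{1/4}-\bar{\mathsf d})\I_{\{S<\infty\}}$. Then $H=H'$ outside an event of negligible probability, and $|H|,|H'|\le\mathsf d+\bar{\mathsf d}$. So Lemma \ref{l:avg} applies. As $\Ee H=0$, it shows that $\Ee[HF]$ is negligible. By \eqref{e:V}, we may replace $1-U$ by $1/2$ in the expectation on the right of \eqref{e:disc}, with a negligible error. Thus $\Ee[\mathsf d|F|^2]$ is negligible. Using \eqref{e:V} again, so is $\Ee^*[\mathsf d|V'-1|^2]$, where $V':=2U'$.

Finally, $Q_\xi V'=(1-\lambda')V'+2\lambda'(V'-1)$. Iterating this identity, as in Step 3 of the proof of Theorem \ref{T:main}, gives
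$$
\sup_n|Q_\xi^n1-(1-\lambda')^n|\le4\sup_nQ_0^n|V'-1|.
$$
The operator $Q_0$ is a self-adjoint Markov operator on $L^2(\mathsf d\,d\Pp^*)$. The maximal function of the even powers of such an operator is bounded on $L^2$ \cite{Ro,St61}. Applying this to $|V'-1|$ and to $Q_0|V'-1|$ controls all powers. Since $\mathsf d\ge1$ and $\sup_n|(1-\lambda')^n-e^{-n\lambda'}|\lesssim\lambda'$, the last statement of Theorem \ref{T:main} follows. \qed

\begin{thebibliography}{99}

\bibitem{Be} N. Berger: Transience, recurrence and critical behavior for long-range percolation, \emph{Comm. Math. Phys.} {\bf 226} (2002).

\bibitem{BT} N. Berger and Y. Tokushige: Scaling limits for random walks on long range percolation clusters, arXiv:2403.18532.

\bibitem{BGT} N. H. Bingham, C. M. Goldie and J. L. Teugels: \emph{Regular Variation}, Cambridge University Press, 1987.

\bibitem{Bi} M. Biskup: On the scaling of the chemical distance in long-range percolation models, \emph{Ann. Probab.} {\bf 32} (2004).

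\bibitem{BRD} A. Bou-Rabee and P. Dario: Quantitative homogenization for the critical long-range random conductance model, arXiv:2604.21143.

\bibitem{CCKW21} X. Chen, Z.-Q. Chen, T. Kumagai and J. Wang: Homogenization of symmetric stable-like processes in stationary ergodic media, \emph{SIAM J. Math. Anal.} {\bf 53} (2021).

\bibitem{CCKW} X. Chen, Z.-Q. Chen, T. Kumagai and J. Wang: Quantitative stochastic homogenization for random conductance models with stable-like jumps, arXiv:2306.15855.

\bibitem{CGW} X. Chen, C. Gu and J. Wang: Quantitative stochastic homogenization for long-range random walks with critical jump index, arXiv:2604.21162.

\bibitem{CKW} X. Chen, T. Kumagai and J. Wang: Random conductance models with stable-like jumps: quenched invariance principle, \emph{Ann. Appl. Probab.} {\bf 31} (2021).

\bibitem{CKK} Z.-Q. Chen, P. Kim and T. Kumagai: Discrete approximation of symmetric jump processes on metric measure spaces, \emph{Probab. Theory Related Fields} {\bf 155} (2013).

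\bibitem{CN} J. G. Conlon and A. Naddaf: On homogenization of elliptic equations with random coefficients, \emph{Electron. J. Probab.} {\bf 5} (2000).

\bibitem{CS1} N. Crawford and A. Sly: Simple random walk on long range percolation clusters I: heat kernel bounds, \emph{Probab. Theory Related Fields} {\bf 154} (2012).

\bibitem{CS2} N. Crawford and A. Sly: Simple random walk on long-range percolation clusters II: scaling limits, \emph{Ann. Probab.} {\bf 41} (2013).

\bibitem{FH} F. Flegel and M. Heida: The fractional $p$-Laplacian emerging from homogenization of the random conductance model with degenerate ergodic weights and unbounded-range jumps, arXiv:1904.06889.

\bibitem{Ki} S. Kirkpatrick: Percolation and conduction, \emph{Rev. Mod. Phys.} {\bf 45} (1973).

\bibitem{Ro} G.-C. Rota: An ``Alternierende Verfahren'' for general positive operators, \emph{Bull. Amer. Math. Soc.} {\bf 68} (1962).

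\bibitem{St61} E. M. Stein: On the maximal ergodic theorem, \emph{Proc. Nat. Acad. Sci. U.S.A.} {\bf 47} (1961).

\bibitem{St} E. M. Stein: \emph{Topics in Harmonic Analysis Related to the Littlewood--Paley Theory}, Princeton University Press, 1970.

\bibitem{TS} F. Thiel and I. M. Sokolov: Effective medium approximation for lattice random walks with long-range jumps, arXiv:1604.06621.

\end{thebibliography}

\end{document}
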